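\documentclass[runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cell}{\operatorname{cell}}
\newcommand{\Bad}{\operatorname{Bad}}

\begin{document}
\title{Compact Distance Sensitivity Oracles with Optimal Stretch and Fast Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
An $f$-edge fault-tolerant distance sensitivity oracle ($f$-DSO) with stretch $\sigma$
receives two vertices $s,t$ of a graph $G$ and a set $F$ of at most $f$ edges, and
approximates the distance from $s$ to $t$ in $G-F$ within a factor $\sigma$.

We give deterministic $f$-DSOs with stretch exactly $2k-1$, for every integer $k\ge2$, in
undirected graphs with polynomially bounded weights. For $f=o(\log n/\log\log n)$, the space
is $n^{1+1/k+o(1)}$ and the query time is polylogarithmic. For arbitrary $f$ and constants
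$k$ and $\alpha>0$, the space is $n^{1+1/k+\alpha}(f\log n)^{O(1)}$ and the query time is
$(f\log n)^{O(1)}$. Consequently, for constant $k$, the trade-off of Thorup and Zwick
[JACM 2005] survives $n^{o(1)}$ failures up to factors $n^{o(1)}$. Under the Erd\H{o}s girth
conjecture, neither the space nor this range of $f$ can be improved by a polynomial factor.

The previous oracle with stretch $2k-1$, by Bil\`o et al.\ [WADS 2023], needs
$f=o(\log n/\log\log n)$, space $n^{1+1/k+\alpha+o(1)}$, and query time $\Omega(n)$.
The oracle of Haeupler et al.\ [2026] has fast queries for large $f$, but stretch $O(k^4)$.
\end{abstract}

\section{Introduction}

A device that routes traffic often has to estimate distances in a network that is too large
to store and in which some links are temporarily down. Without failures, this is the task of
a \emph{distance oracle}. Thorup and Zwick~\cite{TZ05} achieved stretch $2k-1$ with space
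$O(kn^{1+1/k})$ and query time $O(k)$, and that space is essentially necessary under the
Erd\H{o}s girth conjecture. We study the same trade-off with failures. An \emph{$f$-edge
fault-tolerant distance sensitivity oracle} ($f$-DSO) for $G=(V,E)$ is queried with
$s,t\in V$ and $F\subseteq E$, where $|F|\le f$. It has \emph{stretch} $\sigma$ if its answer
always lies between $d_{G-F}(s,t)$ and $\sigma\cdot d_{G-F}(s,t)$. We call $f$ its
\emph{sensitivity}.

Several $f$-DSOs use subquadratic space.\footnote{Space is counted in words of $O(\log n)$
bits, and $\Ot(\cdot)$ hides factors polylogarithmic in $n$.} The first, by Chechik,
Langberg, Peleg, and Roditty~\cite{CLPR12}, has size $\Ot(fkn^{1+1/k})$ and query time
$\Ot(f)$, but stretch $(8k-2)(f+1)$. For unweighted graphs, Bil\`o et al.~\cite{STOC23}
obtained stretch $3+\varepsilon$ with query time about $n^{\gamma}$ and space about
$n^{2-\gamma/(f+1)}$. A later oracle~\cite{FOCS24} has near-additive stretch, again with
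space that tends to quadratic as $f$ grows. Haeupler, Long, Roeyskoe, and
Saranurak~\cite{HLRS26}, improving on~\cite{HLS24}, recently achieved stretch $O(k^4)$, space
$\Ot(f^4n^{1+1/k})$, and query time $\Ot(f^5n^{1/k})$ for all $f$.

Stretch $2k-1$ has so far required slow queries. One can store a fault-tolerant
spanner~\cite{BDPV18,BDR22} and search it in time about $n^{1+1/k}$. The work closest to
ours is by Bil\`o, Choudhary, Cohen, Friedrich, Krogmann, and Schirneck~\cite{WADS23}. For
$f=o(\log n/\log\log n)$ and $0<\alpha<1$, their oracle has stretch $2k-1$, space
$kn^{1+1/k+\alpha+o(1)}$, preprocessing time $kmn^{1+1/k+\alpha+o(1)}$, and query time
$\Ot(n^{1+\frac1k-\frac{\alpha}{k(f+1)}})$.

We improve their theorem for all $k\ge2$. In their range of $f$, we make the query time
polylogarithmic, remove the factor $n^\alpha$ from the space, and reduce the preprocessing
time to $mn^{1/k+o(1)}$. For constant $k$ we also remove the restriction on $f$: with the
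factor $n^\alpha$ in the space, both space and query time depend only polynomially on $f$.

\medskip\noindent\textbf{Our techniques.}
We reduce a query to paths that keep a distance from the failures comparable to their own
length. This loses an additive error, which we recover by showing that the Thorup--Zwick
estimate has slack on a suitably chosen subpath. For small $f$, the remaining paths are
preserved by a small family of graphs. For large $f$, we describe them by a constant number
of balls and keep a representative family of such descriptions.

Several ingredients come from earlier work. Tree covers were used under failures
in~\cite{CLPR12}, and cutting Euler tours at failures is standard, see
\cite{DP20,HLRS26}. The distinction between paths near to and far from the failures, with an
induction over pairs of special vertices, is due to Chechik, Cohen, Fiat, and
Kaplan~\cite{CCFK17}. Gaining slack from balls that fail to intersect goes back to
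P\u{a}tra\c{s}cu, Roditty, and Thorup~\cite{PR14,PRT12}. Our family of graphs adapts the
replacement path coverings of Weimann and Yuster~\cite{WY13}, derandomized by hashing as by
Karthik and Parter~\cite{KP21}. Our representative families~\cite{Monien85} come from a metric
version of a counting rule of Fafianie and Kratsch~\cite{FK14}.

\medskip\noindent\textbf{Other related work.}
With at least quadratic space, there are exact~\cite{DG24,DR22} and
$(1+\varepsilon)$-approximate~\cite{CCFK17} $f$-DSOs. Das and Gupta~\cite{DasG26} treat one
source and two failures in subquadratic space. Vertex failures are handled by Duan, Gu, and
Ren~\cite{DGR21} and, with stretch $O(k^6)$ in compact space, by Long~\cite{Long26}.
Fault-tolerant distance labels have stretch $O(kf)$ in the work of Dory and
Parter~\cite{DoryP21} and $O(k^4)$ in~\cite{HLRS26}.

\medskip\noindent\textbf{Outline.}
Section~\ref{sec:overview} explains the approach and states the results, and
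Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:reduction} contains the reduction
shared by both oracles. Sections~\ref{sec:small} and~\ref{sec:large} treat small and large
sensitivity. The remaining proofs are in Appendix~\ref{app}.

\section{Overview}\label{sec:overview}

A replacement path covering is a family of subgraphs such that, for every $F$, each
replacement path with at most $L$ edges is preserved in a member that avoids $F$. It has
about $L^f$ members. The oracle in~\cite{WADS23} takes $L=n^{\alpha/(f+1)}$ and joins short
paths at about $n/L$ pivots, and the number of pivots makes its queries slow.

We count clusters instead of edges. A path of length $\lambda$ can be covered by few clusters
whose diameter is a small fraction of $\lambda$, however many edges it has. If the path stays
far from the failures, none of these clusters contains one. We call such a path \emph{clear}.
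If the path comes close to a failure, it enters one of a few intact pieces of a cluster tree,
which we call \emph{ports}. We can break the path there and make a short detour to a fixed
vertex of the port, its \emph{anchor}.

The detours would give stretch slightly above $2k-1$. To pay for them, consider a subpath
from $a$ to $b$ and a vertex $c$ on it that lies in a port. If $c$ is in the lowest-level
Thorup--Zwick bunch of $a$, we learn the distance from $a$ to that port almost exactly.
Otherwise the first pivot of $a$ is no farther from $a$ than $c$ is, and the estimate for
$(a,b)$ improves by twice the length of the part from $c$ to $b$. We show that every
replacement path has a subpath, made of at most eight clear paths, on which either gain
covers the detours. The rest of the path is handled by induction. This argument needs
$k\ge2$. Combined with a covering that deletes whole clusters, it gives our first result.

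Throughout, $G$ is undirected with $n$ vertices, $m\ge n$ edges, and weights in
$[1,\mathrm{poly}(n)]$.

\begin{theorem}\label{thm:small}
For all integers $k\ge2$ and $1\le f=O(\log n/\log\log n)$, there is a deterministic $f$-DSO
for $G$ with stretch $2k-1$, space $n^{1+1/k}(\log n)^{O(f)}$, preprocessing time
$mn^{1/k}(\log n)^{O(f)}$, and query time $\Ot(1)$.
\end{theorem}

The factor $(\log n)^{O(f)}$ is $n^{o(1)}$ if $f=o(\log n/\log\log n)$. For larger $f$, we
use a cover whose trees have diameter only a constant times the covering radius. Since the
reduction loses nothing, its parameters do not depend on $f$, and a clear path is then
described by a \emph{constant} number $L$ of balls and edges. Among all descriptions between
two given vertices, $(f\log n)^{O(L)}$ suffice for every failure set. We build the
Thorup--Zwick hierarchy directly on these descriptions.

\begin{theorem}\label{thm:large}
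For all integers $k\ge2$ and $f\ge1$ and every $0<\alpha\le1$, there is a deterministic
$f$-DSO for $G$ with stretch $2k-1$, space $n^{1+1/k+\alpha}(f\log n)^{c}$, query time
$(f\log n)^{c}$, and preprocessing time $n^{O(c)}$, where $c=O(3^kk^2/\alpha^2)$.
\end{theorem}

The constants hidden here are absolute, so $\alpha$ may depend on $n$. Choosing
$\alpha=(\log(f\log n)/\log n)^{1/3}$ gives the following, with superpolynomial preprocessing
time.

\begin{corollary}\label{cor:subpoly}
For every constant $k\ge2$ and every $f=n^{o(1)}$, there is an $f$-DSO for $G$ with stretch
$2k-1$, space $n^{1+1/k+o(1)}$, and query time $n^{o(1)}$.
\end{corollary}

The spanner lower bound of Bodwin, Dinitz, Parter, and Vassilevska Williams~\cite{BDPV18}
carries over to oracles. It shows that the space in Corollary~\ref{cor:subpoly} is optimal up
to $n^{o(1)}$ and that it cannot be attained for $f=n^{\Omega(1)}$.

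\begin{proposition}\label{prop:lower}
Fix $k\ge2$ and assume the girth conjecture for $k$, which is known for $k\in\{2,3,5\}$. For
$f\le n$, every $f$-DSO with stretch below $2k$ needs
$\Omega(f^{\frac12-\frac1{2k}}n^{1+1/k})$ bits on some graph with weights in $\{1,2k\}$.
\end{proposition}

The second oracle can also be distributed over the graph.

\begin{corollary}\label{cor:labels}
In the setting of Theorem~\ref{thm:large}, vertices and edges can be given labels of size
$n^{1/k+\alpha}(f\log n)^{O(c)}$ such that the labels of $s$, $t$, and the edges in $F$
determine a $(2k-1)$-approximation of $d_{G-F}(s,t)$.
\end{corollary}

We do not obtain stretch $2k-1$ with an exponent of $f$ that is independent of $k$ and
$\alpha$. When $f$ is a sufficiently large power of $n$, or $k$ grows quickly and $f$ is
beyond the range of Theorem~\ref{thm:small}, the oracle of~\cite{HLRS26} therefore remains
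incomparable to ours.

\section{Preliminaries}\label{sec:prelims}

\textbf{Paths and scales.}
The weight of an edge $e$ is $w(e)\in[1,W]$ with $W=\mathrm{poly}(n)$, and path lengths fit
in $O(1)$ words. We write $|P|$ for the length of a path $P$ and $P[a..b]$ for its subpath
from $a$ to $b$. Its \emph{interior} vertices are all but its two ends. Failing edges are
given by their endpoints, and $V(F)$ is the set of these endpoints. When $F$ is fixed, $d$
stands for $d_{G-F}$. The distance to an empty set is $\infty$. The set of \emph{scales} is
$\Lambda=\{1,2,4,\dots,2^{\lceil\log_2 nW\rceil}\}$.

\medskip\noindent\textbf{Tree covers.}
We use the sparse covers of Awerbuch and Peleg~\cite{AP90} in the following form, proved in
Appendix~\ref{app} for completeness.

\begin{lemma}\label{lem:cover}
Let $\kappa\ge1$ be an integer, $D=12\kappa$, and $\rho\in\Lambda$. One can compute
deterministically, in time $\Ot(mn^{2/\kappa})$, a family of subtrees of $G$ of diameter at
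most $D\rho$. It consists of $O(n^{1/\kappa}\log n)$ \emph{layers} of vertex-disjoint trees.
Every vertex $v$ has a \emph{home tree} $T_\rho(v)$ that contains all vertices $u$ with
$d_G(u,v)\le\rho$.
\end{lemma}

\noindent\textbf{Pivots and bunches.}
We need the deterministic Thorup--Zwick construction of Roditty, Thorup, and Zwick, applied
to each connected component.

\begin{lemma}[\cite{RTZ05,TZ05}]\label{lem:tz}
Let $H$ be a graph on $V$ with $O(m)$ edges and positive weights, and let $k=O(\log n)$. In
deterministic time $\Ot(mn^{1/k})$, one can compute sets
$V=A_0\supseteq\dots\supseteq A_k=\emptyset$ and, for all $v\in V$ and $i<k$, a vertex
$p_i(v)\in A_i$ closest to $v$ (if one is reachable) and the bunch
$B_i(v)=\{u\in A_i: d_H(v,u)<d_H(v,A_{i+1})\}$, together with their distances from $v$. The
total size is $\Ot(n^{1+1/k})$.
\end{lemma}

All tables are stored as balanced search trees.

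\section{Reduction to Clear Paths}\label{sec:reduction}

Fix $k\ge2$ and $\kappa$, compute the cover of Lemma~\ref{lem:cover} for every scale, and set
\[ D=12\kappa,\qquad K=8kD. \]

\subsection{Ports}

Write the Euler tour of each tree as a sequence of vertices, and build a balanced binary tree
over its positions. Each node corresponds to a contiguous part of the tour, which we call a
\emph{segment}. A segment $X$ \emph{holds} a vertex if the first occurrence of that vertex in
the tour lies in $X$. Its \emph{anchor} $x_X$ is its first vertex, and its \emph{radius} is
$r(X)=D\rho$, where $\rho$ is the scale of the tree. Its \emph{spokes} are virtual edges of
weight $r(X)$ from $x_X$ to each other vertex it holds. In addition, every vertex $v$ has a
\emph{trivial} segment with anchor $v$ and radius $0$ that holds only $v$.

Segments with the same scale, layer, and depth in the binary tree form a \emph{class}. The
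trivial segments form one more class. There are $\Gamma=O(n^{1/\kappa}\log^3n)$ classes.
Within a class, each vertex is held by at most one segment and each edge is traversed by at
most two. We store the segments, the trees containing each vertex, and the tour positions of
each tree edge in $\Ot(n\Gamma)$ space.

Now fix a query $(s,t,F)$. A segment is \emph{broken} if it traverses an edge of $F$, and
\emph{intact} otherwise. A class has at most $2f$ broken segments. The edges traversed by a
segment form a subtree of its tree, so
\begin{equation}\label{eq:intact}
 d(x_X,v)\le r(X)\quad\text{whenever $X$ is intact and holds $v$.}
\end{equation}
The \emph{ports} of the query are
\begin{enumerate}
\item[(a)] the maximal intact segments of $T_\rho(z)$ for all $z\in V(F)$ and
$\rho\in\Lambda$, and
\item[(b)] the trivial segments of $s$, of $t$, of the vertices in $V(F)$, and of the anchors
of the ports in (a).
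\end{enumerate}
A maximal intact segment is a whole tour or a child of a broken segment, and each tree has
$O(f\log n)$ broken segments. So there are $O(f^2\log^2n)$ ports, and they can be listed in
time $\Ot(f^2)$. Let $Z$ be the set of their anchors.

For a vertex $p$, let $\psi(p)$ be the minimum of $r(X)/D$ over the ports $X$ holding $p$, or
$\infty$ if there is none. Then $\psi(p)\in\{0,\infty\}\cup\Lambda$, and $\psi$ vanishes on
$Z\supseteq V(F)$. The maximal intact segments of a tree partition its tour. If
$d_G(p,z)\le\rho$ for some $z\in V(F)$, then $p$ lies in $T_\rho(z)$, so $\psi(p)\le\rho$.
Hence
\begin{equation}\label{eq:psi}
 \psi(p)\le 2\,d_G(p,V(F)).
\end{equation}

\subsection{Choosing a Subpath}

For a path $R$, let $\psi(R)$ be the larger value of $\psi$ at its two ends. We call $R$
\emph{long} if $|R|>0$ and $|R|\ge K\psi(R)$. We call it \emph{tame} if
$\psi(p)\ge|R|/(5K)$ for all its interior vertices $p$.

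\begin{lemma}\label{lem:subpath}
Let $P$ be a path with at least one edge and $\psi(P)=0$. There are subpaths
$Q_1\subseteq Q\subseteq P$ such that $Q_1$ is long,
$K\psi(Q)\le\min\{|Q_1|,\,|Q|-|Q_1|\}$, and $Q$ is a concatenation of at most eight tame
paths.
\end{lemma}

\begin{proof}
For $\theta\in\{0,1,2,4,\dots\}$, a \emph{$\theta$-gap} is a subpath of $P$ with at least one
edge, with $\psi\le\theta$ at its ends and $\psi>\theta$ in its interior. Every subpath $R$
with $\psi(R)\le\theta$ is a concatenation of $\theta$-gaps. A $\theta$-gap $R$ is
\emph{rich} if it contains a long subpath $R'$, its \emph{witness}, with
$\min\{|R'|,|R|-|R'|\}\ge K\theta$. Every $0$-gap is rich, being its own witness.

Let $Q^*$ be a rich $\theta$-gap with $\theta$ as large as possible, and put
$\eta=\max\{1,2\theta\}$. No $\eta$-gap is rich. The interior vertices of $Q^*$ have
$\psi\ge\eta$, so every subpath of $Q^*$ of length less than $K\eta$ is tame.

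We claim that every $\eta$-gap $R\subseteq Q^*$ is a concatenation of at most three tame
paths. We may assume $|R|\ge K\eta$. Let $\eta_1\ge\eta$ be the largest power of two such
that $R$ contains an $\eta_1$-gap $R_1$ with $|R_1|\ge K\eta_1$. The path $R_1$ is long and
$R$ is not rich, so $|R|-|R_1|<K\eta$. Thus the parts of $R$ before and after $R_1$ are tame.

Suppose that $|R_1|\ge5K\eta_1$. By the choice of $\eta_1$, the path $R_1$ is a concatenation
of $2\eta_1$-gaps that are each shorter than $2K\eta_1$. It therefore has a prefix $R'$ with
$\psi(R')\le2\eta_1$ and $2K\eta_1\le|R'|<4K\eta_1$. This prefix is long, and
$|R|-|R'|>K\eta_1\ge K\eta$. Then $R$ is rich, a contradiction. So $|R_1|<5K\eta_1$, which
makes $R_1$ tame and proves the claim.

Finally, cut \emph{blocks} from $Q^*$, beginning at one end. A block ends at the first vertex
with $\psi\le\eta$ at which its length is at least $K\eta$. Each block is a possibly empty
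path shorter than $K\eta$ followed by one $\eta$-gap, so it consists of at most four tame
paths. What remains after the last block is shorter than $K\eta$. If there are at least two
blocks, let $Q_1$ be the first and let $Q$ consist of the first two. Otherwise, take $Q=Q^*$
and let $Q_1$ be its witness.\qed
\end{proof}

\subsection{From Local Estimates to Stretch $2k-1$}

A path $R$ in $G-F$ is \emph{clear} if $d_G(p,V(F))\ge|R|/(10K)$ for all its interior
vertices $p$. A path is \emph{admissible} if it is a concatenation of at most eight clear
paths. Both properties pass to subpaths. By~\eqref{eq:psi}, tame paths in $G-F$ are clear.

\begin{definition}
A \emph{local estimate} assigns a value $\delta(X,Y)$ to every ordered pair of ports such
that the following hold.
\begin{enumerate}
\item[(E1)] $\delta(X,Y)\ge d(x_X,x_Y)$.
\item[(E2)] Let $Q$ be an admissible path from $a$ to $b$, let $c$ be a vertex of $Q$, and
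let $X,Y,U$ be ports holding $a,b,c$, respectively. Put $\ell=r(X)+|Q|+r(Y)$ and
$\ell'=r(X)+|Q[a..c]|$. Then
\[ \delta(X,U)\le\ell'+r(U)\qquad\text{or}\qquad\delta(X,Y)\le(2k-3)\ell+2\ell'. \]
\end{enumerate}
\end{definition}

Both of our oracles compute a local estimate. They then build the multigraph $H^F$ on $Z$
that has an edge $\{x_X,x_Y\}$ of weight $\delta(X,Y)$ for each pair of ports, and return
$d_{H^F}(s,t)$. This last step takes time $\Ot(f^4)$.

\begin{lemma}\label{lem:stretch}
For all $u,v\in Z$, we have $d(u,v)\le d_{H^F}(u,v)\le(2k-1)\,d(u,v)$.
\end{lemma}

\begin{proof}
The lower bound follows from (E1). For the upper bound, put $\sigma=2k-1$ and use induction
on $d(u,v)$, which takes finitely many values. We may assume $0<d(u,v)<\infty$. Let $P$ be a
shortest $u$-$v$-path in $G-F$, and take $Q_1\subseteq Q=P[a..b]$ from
Lemma~\ref{lem:subpath}, with $a$ before $b$. Then $Q$ is admissible. Let $c$ be the last
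vertex of $Q_1$ and $\Delta=|Q|-|Q_1|$. After reversing $P$ if necessary,
$|P[c..b]|\ge\Delta/2$. Choose ports $X,Y,U$ of minimum radius holding $a,b,c$. Since
$D/K=1/(8k)$,
\[ r(X),\,r(Y)\le\frac{\min\{|Q_1|,\Delta\}}{8k},\qquad r(U)\le\frac{|Q_1|}{8k}. \]
By~\eqref{eq:intact}, the distances $d(u,x_X)$, $d(x_Y,v)$, and $d(x_U,v)$ are at most
\[ |P[u..a]|+r(X),\qquad r(Y)+|P[b..v]|,\qquad r(U)+|P[c..v]|, \]
respectively. Each of the three subpaths omits $Q_1$, and each radius is smaller than
$|Q_1|$. So all three bounds are below $|P|$, and the induction hypothesis applies to these
three pairs.

Suppose the first alternative of (E2) holds. Going through $x_X$ and $x_U$ gives
\begin{align*}
d_{H^F}(u,v)&\le\sigma|P|-(\sigma-1)|P[a..c]|+(\sigma+1)\bigl(r(X)+r(U)\bigr)\\
&\le\sigma|P|-2|Q_1|+|Q_1|/2\le\sigma|P|.
\end{align*}
Otherwise, $\ell'\le\ell-\Delta/2$ implies $\delta(X,Y)\le\sigma\ell-\Delta$. Going through
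$x_X$ and $x_Y$ gives
\[ d_{H^F}(u,v)\le\sigma|P|+2\sigma\bigl(r(X)+r(Y)\bigr)-\Delta
 \le\sigma|P|+\frac{\sigma}{2k}\Delta-\Delta\le\sigma|P|. \]
This completes the induction.\qed
\end{proof}

In the algorithms below, every $\delta(X,Y)$ starts at $\infty$. To \emph{offer} a number to
it means to replace it by that number if the number is smaller.

\section{Small Sensitivity}\label{sec:small}

We now prove Theorem~\ref{thm:small}. Set $\kappa=\lceil\log_2n\rceil$. We may assume
$k\le\kappa$, since larger $k$ changes $n^{1/k}$ by at most a factor $2$. Each cover has
$O(\log n)$ layers, and $D$, $K$, $\Gamma$, and $f$ are all polylogarithmic.

\subsection{Preprocessing}

For $\rho\in\Lambda\cup\{0\}$ and $e\in E$, let $\cell_\rho(e)$ be the edge $e$ itself if
$w(e)>\rho$. Otherwise, let it be the tree $T_\rho(p)$, where $p$ is the endpoint of $e$ with
the smaller index. This tree contains both endpoints of $e$. Define $\Bad_0=F$ and
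$\Bad_\rho=F\cup\{T_\rho(z):z\in V(F)\}$ for $\rho\in\Lambda$. The set $\Bad_\rho$ has at
most $3f$ elements and contains the cell of every failing edge.

\begin{lemma}\label{lem:cells}
For every clear path $R$, there is a $\rho\in\Lambda\cup\{0\}$ such that
$\{\cell_\rho(e):e\in E(R)\}$ has $O(KD\log n)$ elements and is disjoint from $\Bad_\rho$.
\end{lemma}

\begin{proof}
If $|R|\le10KD$, take $\rho=0$. Otherwise, let $\rho$ be the largest scale below
$|R|/(10KD)$, so that $|R|\le20KD\rho$. Fewer than $20KD$ edges of $R$ are heavier than
$\rho$, and none of them is in $F$. Every other edge $e$ of $R$ is shorter than $R$, so one of
its endpoints $p$ is interior. If $\cell_\rho(e)=T_\rho(z)$ for some $z\in V(F)$, then
$d_G(p,z)\le D\rho<|R|/(10K)$, which is impossible.

To count the trees, split $V(R)$ greedily into at most $20KD+1$ groups, each within distance
$\rho$ of its first vertex. The home trees of a group all contain that vertex, so there is at
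most one of them per layer.\qed
\end{proof}

Give the vertex pairs, trees, and segments distinct integer names below $n^{O(1)}$. The
\emph{residue} of an object modulo a prime is that of its name. Let $\mathcal P$ consist of
the first $J$ primes, where $J$ is a sufficiently large multiple of $fKD\log^2n$. These primes
are polylogarithmic in $n$. An \emph{index} $\tau$ consists of
\begin{itemize}
\item a prime $q\in\mathcal P$,
\item values $\rho_1,\dots,\rho_8\in\Lambda\cup\{0\}$ and sets $S_1,\dots,S_8$ of at most
$3f$ residues each,
\item two classes and a set $S$ of at most two residues.
\end{itemize}
There are $(\log n)^{O(f)}$ indices. The graph $G_\tau$ on $V$ contains each $e\in E$ such
that, for at least one $j$, the residue of $\cell_{\rho_j}(e)$ is not in $S_j$. It also
contains the spokes of each segment in the two classes whose residue is in $S$. It has at
most $m+2n$ edges, and we write $d_\tau$ for its distances.

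For each $G_\tau$, we store the pivots and bunches of Lemma~\ref{lem:tz}. For each vertex $v$
and each segment $U$, of any class, that holds a vertex of $B_0(v)$, we also store
\[ e_\tau(v,U)=\min\{d_\tau(v,u): u\in B_0(v)\text{ is held by }U\}. \]
This multiplies the size by $O(\Gamma)$. The graphs themselves are then discarded. The space
and preprocessing time are as stated in Theorem~\ref{thm:small}.

\subsection{Query Algorithm}

We go through all ordered pairs of ports $X,Y$, all $q\in\mathcal P$, and all
$\rho_1,\dots,\rho_8$. We complete them to an index $\tau$ as follows: $S_j$ is the set of
residues of $\Bad_{\rho_j}$, the two classes are those of $X$ and $Y$, and $S$ consists of the
residues of $X$ and $Y$. We skip $\tau$ if a broken segment in one of the two classes has its
residue in $S$. Otherwise, with $x=x_X$ and $y=x_Y$, we do the following.
\begin{enumerate}
\item For each port $U$ for which $e_\tau(x,U)$ is stored, offer $e_\tau(x,U)+r(U)$ to
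$\delta(X,U)$.
\item For each $i\ge1$ with $p_i(x)\in B_i(y)$, offer $d_\tau(x,p_i(x))+d_\tau(y,p_i(x))$ to
$\delta(X,Y)$. Do the same with $x$ and $y$ exchanged.
\end{enumerate}
This takes polylogarithmic time. By Lemma~\ref{lem:stretch}, the next lemma completes the
proof of Theorem~\ref{thm:small}.

\begin{lemma}\label{lem:smallquery}
The resulting $\delta$ is a local estimate.
\end{lemma}

\begin{proof}
If $\tau$ is not skipped, then $G_\tau$ has no edge of $F$, and all its spokes belong to
intact segments. By~\eqref{eq:intact}, we have $d_\tau\ge d$, and (E1) follows.

For (E2), split $Q$ into clear paths $R_1,\dots,R_8$, some possibly without edges, and take
$\rho_j$ from Lemma~\ref{lem:cells} for $R_j$. We want the cells of $R_j$ to have residues
different from those of $\Bad_{\rho_j}$, for each $j$. We also want $X$ and $Y$ to have
residues different from those of the at most $4f$ broken segments in their classes. These are
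$O(fKD\log n)$ conditions on pairs of distinct names. Each fails for $O(\log n)$ primes, so
some $q\in\mathcal P$ satisfies all of them.

The resulting index $\tau$ is not skipped, and $G_\tau$ contains $Q$ and the spokes of $X$ and
$Y$. Hence $d_\tau(x,y)\le\ell$ and $d_\tau(x,c)\le\ell'$. If $c\in B_0(x)$, then Step~1 gives
$\delta(X,U)\le\ell'+r(U)$. Otherwise, $d_\tau(x,A_1)\le\ell'$.

Suppose that for some $i\ge1$ one of the two anchors, say $x$, is within distance
$\ell'+(i-1)\ell$ of $A_i$. Then $d_\tau(y,p_i(x))\le\ell'+i\ell$. Either $p_i(x)\in B_i(y)$
and Step~2 offers at most $2\ell'+(2i-1)\ell$, or $y$ is within distance $\ell'+i\ell$ of
$A_{i+1}$. Since $A_k=\emptyset$, the first case occurs for some $i\le k-1$.\qed
\end{proof}

\section{Large Sensitivity}\label{sec:large}

We turn to Theorem~\ref{thm:large}, where we may assume $f\le m$. Set
$\kappa=\lceil4/\alpha\rceil$ and
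\[ \beta_i=3^{k-i}D\quad(0\le i\le k),\qquad L_0=400K\beta_0,\qquad
 L=kL_0=O(3^kk^2/\alpha^2). \]
We build a separate structure for every pair of classes. Until the query algorithm, one such
pair is fixed.

\subsection{Routes}

A \emph{route} is a sequence of steps, each beginning where the previous one ends. A step
from $p$ to $p'$ has a length and a \emph{token}, and is of one of three kinds.
\begin{itemize}
\item An \emph{edge step} follows an edge $e=\{p,p'\}$ of $G$. Its length is $w(e)$ and its
token is $e$.
\item A \emph{spoke step} follows a spoke $\{p,p'\}$ of a segment $X$ in one of the two
classes. Its length is $r(X)$ and its token is $X$.
\item A \emph{ball step} has a token $(v,\rho)$ with $v\in\{p,p'\}$, $\rho\in\Lambda$, and
$d_G(p,p')\le\rho$. Its length is $d_G(p,p')$.
\end{itemize}
The length of a route is the sum of the lengths of its steps. Routes can be reversed and
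concatenated without changing their tokens. We allow the route with no steps.

We define a metric $\mu$ on the set of all possible tokens by
$\mu((u,\rho),(v,\rho))=d_G(u,v)/\rho$. All other pairs of distinct tokens are at distance
$\infty$. For a failure set $F$, let $\widehat F$ consist of $F$, the broken segments in the
two classes, and $V(F)\times\Lambda$. Then
\[ |\widehat F|\le g:=5f+2f|\Lambda|=O(f\log n). \]
The \emph{clearance} of a route is the minimum $\mu$-distance between one of its tokens and
$\widehat F$, or $\infty$ if there is no such pair.

The query algorithm cannot compute clearances, so it uses a simpler test. A route
\emph{passes} if none of its tokens is a failing edge or a broken segment and, for each of its
tokens $(v,\rho)$, the tree $T_\rho(v)$ contains no vertex of $V(F)$. The test takes time
$\Ot(f)$ per step.

\begin{lemma}\label{lem:pass}
A route with clearance greater than $D$ passes. A passing route from $u$ to $v$ has length at
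least $d(u,v)$.
\end{lemma}

\begin{proof}
The first statement holds because $T_\rho(v)$ has diameter at most $D\rho$. For the second,
consider the steps separately. Edge steps are immediate, and spoke steps are covered
by~\eqref{eq:intact}. For a ball step with token $(v,\rho)$, all vertices of a shortest path
in $G$ between its ends lie in $T_\rho(v)$. That path therefore avoids $F$.\qed
\end{proof}

\begin{lemma}\label{lem:route}
For every admissible path $Q$, there is a route between its ends with at most $L_0-2$ steps,
length at most $|Q|$, and clearance greater than $\beta_0$.
\end{lemma}

\begin{proof}
It suffices to treat a clear path $R$ with at most $40K\beta_0+2$ steps. If
$|R|\le10K\beta_0$, use only edge steps. Otherwise, let $\rho$ be the largest scale below
$|R|/(10K\beta_0)$, so that $|R|\le20K\beta_0\rho$. Begin with an edge step along $R$. While
the current vertex $p$ is not the end of $R$, take a ball step with token $(p,\rho)$ to the
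last vertex $p'$ with $|R[p..p']|\le\rho$. Follow it by an edge step, unless $p'$ is the end.

Each such pair of steps advances by more than $\rho$, which bounds the number of steps. Each
$p$ is interior to $R$, so $d_G(p,V(F))/\rho\ge|R|/(10K\rho)>\beta_0$.\qed
\end{proof}

\subsection{Representative Routes}

Fix $\beta>0$. A route \emph{touches} a token $z$ if one of its own tokens is within
$\mu$-distance $\beta$ of $z$. It touches a set if it touches every element. A set of tokens
is \emph{separated} if its elements have pairwise distances greater than $2\beta$. A route
with at most $L$ steps cannot touch a separated set with more than $L$ elements.

A \emph{$\beta$-filter} receives routes with at most $L$ steps, one at a time. It
\emph{rejects} a route if that route touches some separated set $S$ that is already touched by
at least $(g+1)^{L-|S|}$ accepted routes. Otherwise, it \emph{accepts} the route. The rule
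does not depend on $F$ and can be evaluated in time $n^{O(L)}$. Put $h=(g+1)^L$.

\begin{lemma}\label{lem:filter}
A $\beta$-filter accepts at most $h$ routes. Suppose that at some moment it would reject a
route $R$. Then, for every $F$ for which $R$ has clearance greater than $3\beta$, some route
accepted before that moment has clearance greater than $\beta$.
\end{lemma}

\begin{proof}
By the rule, a separated set $S$ with $|S|\le L$ is never touched by more than
$(g+1)^{L-|S|}$ accepted routes. Taking $S=\emptyset$ gives the first statement.

Let $S$ be a set that causes the rejection of $R$. Every $z\in\widehat F$ is at distance more
than $3\beta$ from the tokens of $R$, and hence more than $2\beta$ from $S$. So $S\cup\{z\}$
is a separated set with $|S|+1$ elements. At most $(g+1)^{L-|S|-1}$ accepted routes touch it,
and none do if $|S|=L$. Summing over the at most $g$ elements of $\widehat F$ gives fewer than
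$(g+1)^{L-|S|}$ routes. Hence some accepted route that touches $S$ touches no element of
$\widehat F$.\qed
\end{proof}

\subsection{Deterministic Pivot Selection}

We construct sets $V=A_0\supseteq\dots\supseteq A_k$, bunches $B_i(v)\subseteq A_i$, and
\emph{pivot routes} from $v$ to $A_{i+1}$. Let $M=\lceil h(1+\ln n)n^{1/k}\rceil$.

Suppose $A_i$ is given, where $i<k$. Initially, $A_{i+1}$ and all $B_i(v)$ are empty. Each
vertex $v$ has a fresh $\beta_{i+1}$-filter and a list of all routes from $v$ to $A_i$ with at
most $(i+1)L_0$ steps. We repeat the following round until all lists are empty.
\begin{enumerate}
\item Each $v$ deletes from its list the routes that its filter would currently reject.
\item Each $v$ orders the endpoints of its remaining routes by the length of the shortest
remaining route to them. It lets $N(v)$ be the first $M$ endpoints, or all of them if there
are fewer, and adds $N(v)$ to $B_i(v)$.
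\item We compute a greedy hitting set for the sets $N(v)$ of size $M$ and add it to
$A_{i+1}$. Each $v$ with $|N(v)|=M$ picks an element of $N(v)$ in the hitting set and feeds
the shortest remaining route to that element to its filter. By Step~1, the route is accepted.
It becomes a \emph{level-$i$ pivot route} of $v$.
\item Each $v$ deletes all routes that end in $N(v)$.
\end{enumerate}

\begin{lemma}\label{lem:pivots}
We have $A_k=\emptyset$ and $|B_i(v)|\le(h+1)M$, and $v$ has at most $h$ pivot routes per
level. Let $R$ be a route from $v$ to a vertex of $A_i\setminus B_i(v)$ with at most
$(i+1)L_0$ steps. If $R$ has clearance greater than $\beta_i$ for some $F$, then $v$ has a
level-$i$ pivot route of length at most that of $R$ and with clearance greater than
$\beta_{i+1}$ for the same $F$.
\end{lemma}

\begin{proof}
In every round, a vertex either gains an accepted route or ends with an empty list. By
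Lemma~\ref{lem:filter}, there are at most $h+1$ rounds, and only the first $h$ can have a set
$N(v)$ of size $M$. This bounds the bunches and the number of pivot routes.

The greedy algorithm hits at most $n$ subsets of $A_i$ of size $M$ with at most
$(1+\ln n)|A_i|/M$ elements. So $|A_{i+1}|\le|A_i|\,n^{-1/k}$. It follows that
$|A_{k-1}|\le n^{1/k}<M$. No set $N(v)$ has size $M$ at level $k-1$, and thus
$A_k=\emptyset$.

A pivot route is no longer than any route that survives Step~4 of the round in which it is
chosen. The route $R$ does not end in $B_i(v)$, so it was deleted in Step~1 of some round. At
that moment, none of the accepted routes was longer than $R$. Now apply
Lemma~\ref{lem:filter} with $\beta_i=3\beta_{i+1}$.\qed
\end{proof}

\subsection{Preprocessing}

To \emph{compress} a set of routes with parameter $\beta$, we feed them to a fresh
$\beta$-filter in order of increasing length and keep the accepted ones. By
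Lemma~\ref{lem:filter}, at most $h$ routes are kept. For every $F$ and every original route
with clearance greater than $3\beta$, some kept route is no longer and has clearance greater
than $\beta$.

At each vertex $v$, we store the following routes with their lengths.
\begin{itemize}
\item The pivot routes of $v$ of all levels.
\item For each $i<k$ and $u\in B_i(v)$, the \emph{bunch routes} to $u$. They are obtained by
compressing, with parameter $\beta_{i+1}$, all routes from $v$ to $u$ with at most
$(i+1)L_0$ steps.
\item For each segment $U$, of any class, that holds a vertex of $B_0(v)$, the \emph{segment
routes} to $U$. They are obtained by compressing, with parameter $\beta_1$, all routes with at
most $L_0$ steps from $v$ to the vertices held by $U$.
\end{itemize}
These are $O((k+\Gamma)h^2M)$ routes of $O(L)$ words each. Summing over the $\Gamma^2$ pairs
of classes, the space per vertex is
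\begin{equation}\label{eq:space}
 n^{1/k+3/\kappa}(f\log n)^{O(L)}.
\end{equation}
There are $n^{O(L)}$ routes with at most $L$ steps, so the preprocessing takes time
$n^{O(L)}$.

\subsection{Query Algorithm}

For each ordered pair of ports $X,Y$, we use the structure built for their two classes. With
$x=x_X$ and $y=x_Y$, we do the following.
\begin{enumerate}
\item For each port $U$ and each passing segment route from $x$ to $U$, offer its length plus
$r(U)$ to $\delta(X,U)$.
\item For each passing pivot route of $x$ and each passing bunch route of $y$ with the same
endpoint, offer the sum of their lengths to $\delta(X,Y)$. Do the same with $x$ and $y$
exchanged.
\end{enumerate}
A vertex has at most $kh$ pivot routes, at most $kh$ bunch routes to a given vertex, and at
most $h$ segment routes to a given segment. The query time is therefore $(f\log n)^{O(L)}$.
By Lemma~\ref{lem:stretch} and~\eqref{eq:space}, the next lemma completes the proof of
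Theorem~\ref{thm:large}.

\begin{lemma}
The resulting $\delta$ is a local estimate.
\end{lemma}

\begin{proof}
Property (E1) follows from Lemma~\ref{lem:pass} and~\eqref{eq:intact}. For (E2), apply
Lemma~\ref{lem:route} to $Q$ and to $Q[a..c]$, and add spoke steps of the intact segments $X$
and $Y$ where needed. This gives a route $R$ from $x$ to $y$ of length at most $\ell$ and a
route $R'$ from $x$ to $c$ of length at most $\ell'$. Both have at most $L_0$ steps and
clearance greater than $\beta_0$. All routes considered below have clearance greater than
$\beta_k=D$, so they pass.

If $c\in B_0(x)$, then $R'$ was among the routes compressed for $U$. Some segment route from
$x$ to $U$ has length at most $\ell'$ and clearance greater than $\beta_1$. Step~1 then gives
$\delta(X,U)\le\ell'+r(U)$. If $c\notin B_0(x)$, Lemma~\ref{lem:pivots} gives the following
statement for $i=1$.
\begin{quote}
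$(*_i)$ One of $x,y$ has a pivot route to a vertex $u\in A_i$ with at most $iL_0$ steps,
length at most $\ell'+(i-1)\ell$, and clearance greater than $\beta_i$.
\end{quote}
Assume $(*_i)$, say for $x$. Since $A_k=\emptyset$, we have $i\le k-1$. The reverse of $R$
followed by the pivot route leads from $y$ to $u$. It has at most $(i+1)L_0$ steps, length at
most $\ell'+i\ell$, and clearance greater than $\beta_i$.

If $u\in B_i(y)$, some bunch route from $y$ to $u$ is no longer and has clearance greater than
$\beta_{i+1}$. Step~2 then offers at most $2\ell'+(2i-1)\ell\le2\ell'+(2k-3)\ell$. If
$u\notin B_i(y)$, Lemma~\ref{lem:pivots} gives $(*_{i+1})$ for $y$. As $(*_k)$ is false, the
first case occurs for some $i$.\qed
\end{proof}

\appendix
\section{Omitted Proofs}\label{app}

\subsection{Proofs Omitted from Section~\ref{sec:overview}}

\begin{proof}[of Proposition~\ref{prop:lower}]
Let $a=\lfloor\sqrt f\rfloor$ and $N=\lfloor n/a\rfloor$. The conjecture provides a graph
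$G_0$ with $N$ vertices, $\Omega(N^{1+1/k})$ edges, and no cycle of length at most $2k$.
Replace each vertex by $a$ copies and each edge by a complete bipartite graph, and pad with
isolated vertices. The result has
$\Omega(a^2N^{1+1/k})=\Omega(f^{\frac12-\frac1{2k}}n^{1+1/k})$ edges. Assign them arbitrary
weights from $\{1,2k\}$.

For an edge $e=\{s,t\}$, let $F$ consist of the other $a^2-1$ edges of its complete bipartite
graph. An $s$-$t$-path in $G-F$ that avoids $e$ projects to a walk in $G_0$ between the ends
of an edge that does not use this edge. It therefore has at least $2k$ edges. Hence
$d_{G-F}(s,t)=w(e)$, and an answer with stretch below $2k$ reveals $w(e)$. Different weight
assignments thus need different data structures.\qed
\end{proof}

\begin{proof}[of Corollary~\ref{cor:labels}]
The label of a vertex contains its name and the routes stored at it for all pairs of classes.
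Each token $(v,\rho)$ is annotated with the name of $T_\rho(v)$. The size is bounded
by~\eqref{eq:space}.

The label of an edge $e$ contains the labels of its endpoints and the names of all trees
containing an endpoint, with the home trees marked. It also describes the root segments of
these home trees, the segments that traverse $e$, and the children of the latter. A
description consists of the segment's name, tree, class, and interval of positions, and the
label of its anchor. This amounts to $O(\Gamma)$ vertex labels, and $4/\kappa\le\alpha$ gives
the stated size.

From the labels of $s$, $t$, and $F$, we can identify all broken segments and all ports, read
the routes stored at the anchors, and test whether a route passes. The query algorithm of
Section~\ref{sec:large} uses nothing else.\qed
\end{proof}

\subsection{Proofs Omitted from Section~\ref{sec:prelims}}

\begin{proof}[of Lemma~\ref{lem:cover}]
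We build one layer at a time. At the start of a layer, let $G'=G$ and declare all vertices
without a home tree \emph{active}. The \emph{volume} of a vertex set is the sum of
$1+\deg_G(u)$ over its elements $u$.

While there is an active vertex $v$, let $C_j$ be the ball of radius $2j\rho$ around $v$ in
$G'$. Take the smallest $j\ge0$ such that both the number of active vertices and the volume
grow by a factor of at most $n^{1/\kappa}$ from $C_j$ to $C_{j+1}$. These two quantities lie
in $[1,n]$ and $[1,n^2]$, respectively, so $j<3\kappa$. Add to the layer a shortest-path tree
$T$ of the ball of radius $(2j+1)\rho$ around $v$ in $G'$. Its diameter is at most
$12\kappa\rho$. Make $T$ the home tree of the active vertices in $C_j$, deactivate all
vertices in $C_{j+1}$, and delete $V(T)$ from $G'$.

We maintain that $G'$ contains the whole ball of radius $\rho$ in $G$ around every active
vertex $u$. Indeed, if $T$ meets this ball, then $u\in C_{j+1}$ and $u$ is deactivated. It
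follows that home trees contain the required balls. The trees of a layer are vertex-disjoint
by construction.

In each layer, at least an $n^{-1/\kappa}$ fraction of the initially active vertices receive a
home tree. So $O(n^{1/\kappa}\log n)$ layers suffice. Growing the balls with Dijkstra's
algorithm takes time near-linear in the volume of $C_{j+1}$. This is at most $n^{1/\kappa}$
times the volume that is deleted, so a layer takes time $\Ot(mn^{1/\kappa})$.\qed
\end{proof}

\end{document}
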